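# A square-root error term in the truncated second main theorem for semi-abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The second main theorem with truncation level one for entire curves in semi-abelian varieties has error term $\varepsilon T(r)$. So does Noguchi's version for $(\exp f,f)$ and its jets. We replace this term by $T(r)^{1/2+\varepsilon}$, for curves of arbitrary growth and for slowly moving targets. The exponent $1/2$ is best possible.

## 1. Introduction

Let $A$ be a complex semi-abelian variety, $f:\mathbb C\to\operatorname{Lie}A$ a nonconstant entire curve, and $x=\exp f$. Let $T=T(r)$ be the order function of $x$ for an ample bundle on an equivariant compactification of $A$. The sign $\|$ means that an inequality holds outside a set of $r$ of finite measure, which may depend on $\varepsilon$.

We use the counting, proximity and order functions of [N]. For a curve $F$ and a closed subscheme $\bar{\mathcal Z}$ of a projective variety, the first main theorem reads
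$$T_F(r,\omega_{\bar{\mathcal Z}})=N(r,F^*\bar{\mathcal Z})+m_F(r,\bar{\mathcal Z})+O(1).$$

### Previous results

Noguchi, Winkelmann and Yamanoi [NWY1] proved a second main theorem for $x$ with a finite truncation level and error $O(\log rT)$. Truncation level one was reached by Yamanoi [Y] for abelian varieties and in [NWY2] in general, with error $\varepsilon T$. These papers also give the bound $\varepsilon T$ for subvarieties of codimension at least two. At level one the error cannot be $O(\log rT)$ [NWY1, Example 5.36].

The main theorem of Noguchi [N] extends both estimates to the jet lifts of $(\exp f,f)$, with error $\varepsilon T+O(\log r)$. Other extensions treat greatest common divisors on tori [LW], moving targets on tori [GSW], curves highly ramified over a toric boundary [RW], and maps from $\mathbb C^p$ [W]. All have error $\varepsilon T$.

For a torus and polynomial $f$, the recent preprint [E] uses sub-Pfaffian geometry and Ax–Schanuel. It describes the common zeros of two coprime exponential polynomials as finitely many polynomial preimages of $\mathbb Z$ together with a remainder. We claim no novelty for common zeros in that case.

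### The new result

**Theorem 1.** *Let $S$ be a projective variety and $y:\mathbb C\to S$ a holomorphic map with $T_y(r)\le T(r)^\varepsilon\ \|$ for every $\varepsilon>0$. Put $F=(x,y)$. Let $\mathcal X$ be the Zariski closure of $F(\mathbb C)$ in $A\times S$, and let $\mathcal Z\subsetneq\mathcal X$ be a reduced closed subscheme.*

*There is a smooth projective equivariant compactification $\bar A$ of $A$ such that the closure $\bar{\mathcal Z}\subset\bar A\times S$ satisfies, for every $\varepsilon>0$:*

1. $T_F(r,\omega_{\bar{\mathcal Z}})\le N_1(r,F^*\mathcal Z)+T(r)^{1/2+\varepsilon}\ \|$;
2. $T_F(r,\omega_{\bar{\mathcal Z}})\le T(r)^{1/2+\varepsilon}\ \|$ *if* $\operatorname{codim}_{\mathcal X}\mathcal Z\ge2$.

The choice $y=(f,f',\dots,f^{(k)})$ is admissible by §2. It gives Noguchi's second main theorem with the new error term. The choices $y=(f',\dots,f^{(k)})$ and $S=\text{point}$ improve the error term of [NWY2] in the same way.

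To our knowledge, no power saving was known for curves of infinite order, or for abelian varieties. We do not treat the other settings mentioned above: targets of growth merely $o(T)$, curves meeting the boundary, and several variables.

**The exponent $1/2$ is optimal in both parts.** In the spirit of the example in [NWY1], take $A=\mathbb G_m^2$ and $x=(e^{2\pi iz},e^{2\pi iz^2})$. This curve is Zariski dense, $T\asymp r^2$, and $x(\mathbb Z)=\{(1,1)\}$. Hence $N\gg T^{1/2}$ for the point $(1,1)$, and $N-N_1\gg T^{1/2}$ for the divisor $(x_1-1)(x_2-1)=0$. Pulling back gives the same examples in the setting of [N].

### Method

Each intersection point yields a period of $A$. We count these periods following the strategy of Pila–Wilkie and Pila–Zannier [PW, PZ]. A transcendental $f$ is not definable in any o-minimal structure, so their counting theorem does not apply.

Instead we cover $|z|\le r$ by $T^\varepsilon$ discs on which differential polynomials in $f$ and $y$ have boundedly many zeros. We adjoin logarithms by Khovanskii's induction [Kh], using Voorhoeve's complex Rolle theorem [Vo]. We then apply the determinant method [BP] on Weierstrass polydiscs, as Binyamini and Novikov do [BN]. Proposition 8(b) prevents the intersection points from escaping to the boundary of $A$. Section 3 recasts the jet argument of [NWY1, NWY2].

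### Quoted results

Besides standard complex analysis and Nevanlinna theory, we use the following.

**(A)** (Ax [Ax]; see also [Ki].) Let $u:N\to\operatorname{Lie}A$ be holomorphic of generic rank $\varrho$ on a connected manifold. Let $B$ be the smallest connected algebraic subgroup with a coset containing $\exp u(N)$. Then the Zariski closure of $(u,\exp u)(N)$ has dimension at least $\dim B+\varrho$.

**(B)** (Bishop [Bi].) A sequence of analytic sets of pure dimension $e$, with volumes bounded on compact sets, has a subsequence converging locally in the Hausdorff sense. The limit is empty or analytic of pure dimension $e$.

**(C)** (Cartwright; see [H, Chapter 2].) If $h=\sum a_jt^j$ takes each value at most $N$ times in $|t|<1$, then $|h(t)|\le C_N(1-|t|)^{-2N}\max_{j\le N}|a_j|$.

**(I)** An irreducible affine curve of degree $d\ge2$ has $O(H^{1/2+\varepsilon})$ integer points of size at most $H$ [BP, P]. An irreducible surface of degree $d\ge4$ in $\mathbb A^n_{\mathbb Q}$ has $O(H^{1+\varepsilon})$ such points, unless it is the preimage of a curve under a linear map $\mathbb A^n\to\mathbb A^{n-1}$ [Ve, Theorem 1.2]. The constants depend only on $d$, $\varepsilon$ and the ambient dimension.

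**(U)** (Ueno, Kawamata, Noguchi; see [Ab].) Let $Z$ be an irreducible closed subvariety of a semi-abelian variety over an algebraically closed field of characteristic zero. The union of the positive-dimensional cosets in $Z$ is closed. It equals $Z$ only if $Z$ has a positive-dimensional stabilizer.

Recall also that $A$ has only countably many connected algebraic subgroups, and acquires no new ones over extensions of $\mathbb C$.

## 2. Slow functions

Write $0\to\mathbb T\to A\to A_0\to0$, with $\mathbb T=\mathbb G_m^\tau$ and $A_0$ abelian. Let $p:\operatorname{Lie}A\to\operatorname{Lie}A_0$ be the projection and $\Lambda=\ker\exp$. There are complex linear forms $l_1,\dots,l_\tau$ which, together with $p$, form coordinates, and such that the real span of $\Lambda$ is $\Lambda_{\mathbb R}=\{\operatorname{Re}l_j=0\ \forall j\}$.

By [NW, §6.1], $T(r)$ is comparable for large $r$ to the mean of $|pf|^2+\sum|\operatorname{Re}l_jf|$ on $|z|=r$. The Poisson and Schwarz formulas therefore give, for large $r<R$,
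$$T(r)\ll\max_{|z|\le r}\big(|f|+|pf|^2\big)\ll\frac R{R-r}\,T(R).\tag{1}$$
In particular $r\ll T$. We define $R=R(r)$ as follows.

- If $f$ is polynomial, then $T\asymp r^d$ for some $d\ge1$. Put $R=2r$.
- Otherwise $\log r=o(\log T)$. Put $R=r+1/\log^2T$.

Call a meromorphic function $a$ *slow* if $T(r,a)\le T^\varepsilon\ \|$ for all $\varepsilon>0$. The slow functions form a differential field $K$, algebraically closed in the field $\mathcal M$ of all meromorphic functions on $\mathbb C$. For $a\in K$,
$$\frac R{R-r}\le T^\varepsilon,\qquad T(R)\ll T,\qquad T(R,a)\le T^\varepsilon\quad\|.\tag{2}$$
For polynomial $f$ this is clear. Otherwise apply Borel's lemma, $U(r+1/\log^2U(r))\le2U(r)\ \|$, to $U=T$ and to $U=T(\cdot,a)+T^{\varepsilon/2}$.

Put $r_1=(r+R)/2$. By (1), (2) and Cauchy's inequality,
$$|f|+|f'|+|pf|^2\le T^{1+\varepsilon}\quad\text{on }|z|\le r_1\quad\|.\tag{3}$$
Thus $z$ and the components of $f$ lie in $K$, as in the key lemma of [N].

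Fix finitely many nonzero $a\in K$. Let $\mathcal E$ be the set of their zeros and poles in $|z|\le(r+3R)/4$. By (2) it has at most $T^\varepsilon$ points, counted with multiplicity. Put $\rho(z)=\min\{R-r,\operatorname{dist}(z,\mathcal E)\}$. The Poisson–Jensen formula and its derivatives give, for fixed $j$ and $|z|\le r_1$,
$$\big|\log|a(z)|\big|\le T^\varepsilon\log\frac{2R}{\rho(z)},\qquad |(a'/a)^{(j)}(z)|\le\frac{T^\varepsilon}{\rho(z)^{j+1}}\quad\|.\tag{4}$$

**Lemma 2.** *Let $E_1,\dots,E_s\subset K$ be nonzero finite-dimensional $\mathbb C$-vector spaces, and let $\varepsilon>0$. For $r$ outside a set of finite measure, $\{|z|\le r\}$ is covered by at most $T^\varepsilon$ discs $\Delta$, each of which has radius $T^{-4}$ or is good. Here good means that the doubled disc $2\Delta$ lies in $|z|\le r_1$, and that every nonzero element of each $E_i$ is holomorphic on $2\Delta$ with fewer than $\dim E_i$ zeros.*

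*Proof.* Let $g_1,\dots,g_m$ be a basis of one of the spaces. Let $W_i$ be the Wronskian of $g_1,\dots,g_i$, with $W_0=1$, and put $b_i=W_i/W_{i-1}\in K^*$. The space is the kernel of
$$(\partial-b_m'/b_m)\cdots(\partial-b_1'/b_1)=\partial^m+\sum_{j\ge1}a_j\partial^{m-j}.$$
Apply (4) to all the $b_i$ of all the spaces. For any fixed $\eta>0$ we get $|a_j|\le(T^\eta/\rho)^j$.

If the coefficients of a monic equation of order $m$ are small enough on $|t|<4$, its nonzero solutions have fewer than $m$ zeros in $|t|<2$. Indeed, as the coefficients tend to zero, normalized solutions accumulate only at nonzero polynomials of degree less than $m$, and Hurwitz's theorem applies.

Hence, for a small constant $c$, every disc with centre $|z|\le r$ and radius $c\rho(z)T^{-\eta}$ is good. Decompose $\{|z|\le r,\ \rho\ge T^{-4}\}$ dyadically according to $\rho$. It is covered by
$$O\big(T^{2\eta}\big((R/(R-r))^2+\#\mathcal E\cdot\log T\big)\big)$$
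good discs. The remaining points lie within $T^{-4}$ of $\mathcal E$. ∎

## 3. Reduction to a counting theorem

From now on $T$ and $K$ are fixed. Lemmas 3 and 4 and Theorem 5 use only two properties of $f$: its components lie in $K$, and (3) holds. Both pass to quotients of $A$. We prove these three statements for all quotients, with the same $T$ and $K$.

Regard $x$ as a point of $A(\mathcal M)$. Let $X\subset A_K$ be the smallest closed $K$-subvariety containing it. It is geometrically irreducible, because $K$ is algebraically closed in $\mathcal M$.

A subset of $\mathbb C$ is *negligible* if it consists of zeros and poles of finitely many nonzero slow functions. A closed subscheme $Z\subset A_K$ has a model over a finitely generated $\mathbb C$-subalgebra of $K$. Evaluation at $z$ gives $Z_z\subset A$. Any finite number of identities and constructible properties over $K$ specialize for $z$ outside a negligible set. Put
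$$\mathcal H(Z)=\{z:x(z)\in Z_z\}.$$
This set is well defined up to a negligible set, and it is countable if $X\not\subset Z$.

Let $\theta_j$ be the invariant vector fields dual to coordinates on $\operatorname{Lie}A$. They extend to every equivariant compactification $\bar A$. The derivation $D=\partial_z+\sum f_j'\theta_j$ acts on $\mathcal O_{\bar A_K}$ and satisfies $(Dg)(x)=g(x)'$. Hence the ideal of the closure $\bar X$ is $D$-stable.

**Lemma 3.**

*(a) Let $W\subset\bar A_K$ have a $D$-stable ideal. If $z_0$ is outside a negligible set and $w\in W_{z_0}$, then $W\supset(X-x(z_0))+w$.*

*(b) No nonempty proper closed subscheme of $X$ has a $D$-stable ideal. There is a connected subgroup $G\subset A$ such that $X$ is the fibre of $A_K\to(A/G)_K$ over a $K$-point.*

*(c) Let $Z\subsetneq X$ be closed. There is a smooth projective equivariant $\bar A$ such that $A\to A/G$ extends to a morphism from $\bar A$ to a compactification of $A/G$, and $\sum_{j\le l}D^j\mathcal I_{\bar Z}=\mathcal O_{\bar X}$ for some $l\ge1$.*

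*Proof.* (a) Evaluate local generators of the ideal of $W$ on the curve $(x(z)-x(z_0))+w$. The resulting functions satisfy a linear homogeneous system regular at $z_0$, and they vanish at $z_0$. So they vanish identically. Now use the minimality of $X$.

(b) The argument of (a) applies in $A_K$ as well. It shows that a nonempty $D$-stable $W\subset X$ contains a translate of $X$, so $W=X$. Taking $W=X$ gives $X_{z_0}=x(z_0)+G$, where $G=\{a\in A(\mathbb C):a+X=X\}$. Thus $G$ is algebraic of dimension $\dim X$. Geometric irreducibility of $X$ gives the rest.

(c) Identify $X_{\bar K}$ with $G_{\bar K}$. Over the generic point of the abelian quotient of $G$, the set $Z$ lies in the zero set of a nonzero Laurent polynomial on the torus of $G$. Take a finite set of characters of $\mathbb T$ containing:

- extensions of all ratios of two monomials of this polynomial;
- a basis of the characters trivial on $\mathbb T\cap G$.

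Define $\bar A$ by a smooth projective fan refining the hyperplane arrangement of these characters. Then $A\to A/G$ extends. Along each $G$-orbit in $\bar X$, the Laurent polynomial divided by one of its monomials is generically regular and not identically zero. So $\bar Z$ contains no geometric $G$-orbit.

The ideal $\sum_jD^j\mathcal I_{\bar Z}$ is $D$-stable, and its zero set lies in $\bar Z$. By (a) and (b), that zero set would contain a $G$-orbit if it were nonempty. So it is empty. ∎

Cover $\bar A$ by finitely many open sets $U^\circ\Subset U$, with $U$ affine. Suppose that $U$ meets $x(\mathbb C)$ and that $g_i\in\mathcal O(U)\otimes K$ generate $\mathcal I_{\bar Z}$ on $\bar X\cap U_K$. By (c),
$$1=\sum_i\sum_{j\le l}c_{ij}(x)\,g_i(x)^{(j)},\qquad c_{ij}\in\mathcal O(U)\otimes K.\tag{5}$$

**Lemma 4.** *Let $Z\subsetneq X$ be closed. Every disc of radius $T^{-4}$ meeting $|z|\le r$ contains at most $T^\varepsilon$ points of $\mathcal H(Z)$ $\|$.*

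*Proof.* By (3), $x$ maps the concentric disc of radius $T^{-3}$ into a single $U^\circ$. Apply (4) to the slow coefficients in (5). Where $\rho\ge T^{-5}$ in this disc, $\log|g_i(x)|$ and $\log|c_{ij}(x)|$ are at most $O(T^\varepsilon\log T)$.

Choose $z_1$ in the small disc with $\rho(z_1)\ge2T^{-5}$. By (5) and Cauchy's inequality, there are $i$ and $z_2$ with $|z_2-z_1|\le T^{-5}$ and $\log|g_i(x)(z_2)|\ge-T^{2\varepsilon}$.

Apply Jensen's formula to $g_i(x)$ on a circle about $z_2$, of radius between $T^{-3}/4$ and $T^{-3}/2$, on which $\rho\ge T^{-5}$. There are $O(T^\varepsilon)$ poles, all at distance at least $T^{-5}$ from $z_2$. So $g_i(x)$ has $O(T^{2\varepsilon})$ zeros in the small disc. ∎

The core of the paper is the following count.

**Theorem 5.** *If $Z\subset X$ is closed of codimension at least two, then for every $\varepsilon>0$*
$$\#\{z\in\mathcal H(Z):|z|\le r\}\le T^{1/2+\varepsilon}\quad\|.$$

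*Proof of Theorem 1, assuming Theorem 5.* We have $y\in S(K)$ and $X\times\{y\}\subset\mathcal X_K$. Hence $\mathcal X$ is $G$-invariant. The $K$-point $(x\bmod G,\,y)$ lies over the generic point of $\mathcal X/G$, and the fibre of $\mathcal X$ over it is $X$. Let $Z$ be the fibre of $\mathcal Z$. It is a base change of a generic fibre, so it is reduced and $\operatorname{codim}_XZ\ge\operatorname{codim}_{\mathcal X}\mathcal Z$.

Take $\bar A$ from Lemma 3(c). Closure commutes with passing to the generic fibre and with field extension, so $\bar{\mathcal Z}$ cuts out $\bar Z$ on $\bar X$. Embed $S$ in a projective space and write $y=(1:y_1:\cdots)$. In (5) we may then take $g_i=P_i(\cdot,y)$, where the $P_i$ are homogeneous equations of $\bar{\mathcal Z}$ over $U$.

Identity (5) gives
$$\frac1{\max_i|g_i(x)|}\le\sum|c_{ij}(x)|\left|\frac{g_i(x)^{(j)}}{g_i(x)}\right|,$$
where terms with $g_i(x)\equiv0$ are omitted. Use this where $x(z)\in U^\circ$. The lemma on the logarithmic derivative yields $m_F(r,\bar{\mathcal Z})\le T^\varepsilon\ \|$.

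By (5) again, $\operatorname{ord}_zF^*\mathcal Z$ exceeds $l$ by at most the sum of the pole orders of finitely many fixed slow functions. Therefore
$$T_F(r,\omega_{\bar{\mathcal Z}})\le N_l(r,F^*\mathcal Z)+T^\varepsilon\quad\|.$$
Since $\log r\ll\log T$, part 2 follows from Theorem 5.

For part 1, let $Z'\subset X$ be defined by $\mathcal I_Z+D\mathcal I_Z$. If $Z'$ contained a divisorial component of the reduced scheme $Z$, that component would have a $D$-stable ideal, contrary to Lemma 3(b). So $Z'$ has codimension at least two. Outside a negligible set, every multiple point of $F^*\mathcal Z$ lies in $\mathcal H(Z')$. Theorem 5 gives $N_l-N_1\le T^{1/2+\varepsilon}\ \|$. ∎

## 4. Tame rings

In §§4, 5 and 7, objects depend on an index $\nu\to\infty$, usually suppressed. The words *bounded* and *fixed* refer to $\nu$. We pass to subsequences freely.

Let $\Omega\subset\mathbb C^m$ be a fixed domain. Let $\mathcal A$ be a ring of sequences of holomorphic functions on $\Omega$, each defined for large $\nu$. Call $\mathcal A$ **tame** if:

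- it contains the coordinates and all sequences of constants, bounded or not;
- it is closed under partial derivatives;
- for each $s\ge0$, any $m+s$ elements of $\mathcal A[v_1,\dots,v_s]$ have boundedly many nondegenerate common zeros in each compact subset of $\Omega\times\mathbb C^s$.

Then $\mathcal A[v]$ is tame on $\Omega\times\mathbb C$. The bounds are automatically uniform in constant parameters, since we may choose the worst parameters for each $\nu$. We record three consequences.

**(T1)** *Finitely many elements of $\mathcal A$ have boundedly many isolated common zeros in a compact set.*

For each $\nu$, take $m$ generic linear combinations for which these zeros remain isolated, and subtract a small regular value. Each isolated zero produces a nondegenerate zero nearby.

**(T2)** *Let $W$ be the zero set of finitely many elements of $\mathcal A$. The union $W^{(e)}$ of its $e$-dimensional components has bounded volume on compact sets. Only boundedly many components meet a given compact set.*

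By Wirtinger's formula, the volume is a sum over the coordinate projections to $\mathbb C^e$ of integrals of fibre cardinalities. Only smooth points of $W$ where the projection is locally biholomorphic matter, and (T1) bounds their number in each fibre. The last assertion follows from Lelong's lower bound for volume.

Call $Y$ an *$e$-dimensional cover at $o$* if the following holds in fixed affine coordinates centred at $o$. The set $Y$ is analytic in a fixed polydisc $P'\times P''$ with $P'\subset\mathbb C^e$. It is empty or of pure dimension $e$, and its projection $\pi$ to $P'$ is proper of bounded degree.

**(T3)** *Let $Y\subset\Omega$ have pure dimension $e$ and bounded volume on compact sets, and let $o\in\Omega$. Along a subsequence, $Y\cap P$ is a cover at $o$ for some $P\Subset\Omega$.*

Take a limit $Y_\infty$ by (B), and choose $P=P'\times P''$ with $Y_\infty\cap(\bar P'\times\partial P'')=\emptyset$. The projection is then proper for large $\nu$, and the volume bounds its degree.

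**Lemma 6.** *Let $\mathcal A$ be tame, and let $\phi$ be a fixed holomorphic function whose partial derivatives lie in $\mathcal A$. Then $\mathcal A[\phi]$ is tame.*

*Proof.* Absorb the additional variables into $\Omega$. Given $g_1,\dots,g_m\in\mathcal A[v]$, we must bound the nondegenerate zeros of $(g,\psi)$, where $\psi=v-\phi$, in a compact subset of $\Omega\times\mathbb C$. Suppose their number tends to infinity.

Subtracting small constants, we may assume that $0$ is a regular value of $g$. Then $\Gamma=\{g=0\}$ is a smooth curve. Along a subsequence there is a point $o$ such that the number of zeros in every neighbourhood of $o$ tends to infinity. By (T2) and (T3), take a cover $\pi:\Gamma\cap P\to P'$ at $o$, scaled so that $P'$ is the unit disc. Discard the components on which $\psi$ is constant, since they contain no nondegenerate zero.

The vector field $\xi h=\det(dg_1,\dots,dg_m,dh)$ is tangent to $\Gamma$ and nowhere zero on it. Both $\xi\pi$ and $\xi\psi$ lie in $\mathcal A[v]$. By (T1) they have boundedly many zeros on the remaining components. Also by (T1), on each component the function $h=d\psi/d\pi=\xi\psi/\xi\pi$ is constant or takes each value boundedly often.

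Choose a circle $\gamma$ about $0$, of radius in $(1/2,3/4)$, at distance at least a fixed $c\in(0,1/4)$ from the projections of those zeros. We may also arrange that $\psi\ne0$ above $\gamma$. On a disc of radius $c$ centred on $\gamma$, each branch of $h$ is holomorphic and zero-free. The image of $\log h$ contains no large disc, because such a disc contains many points congruent modulo $2\pi i$. By Bloch's theorem, $h'/h$ is bounded above $\gamma$.

Consequently the closed curves $\psi(\pi^{-1}\gamma)$ have bounded total absolute curvature. A closed regular curve $\sigma$ winding $n$ times about $0$ has total absolute curvature at least $2\pi|n|$. Indeed, for every $\theta$ the function $\operatorname{Im}(e^{-i\theta}\sigma)$ has at least $2|n|$ zeros, hence so does its derivative, and we integrate over $\theta\in[0,\pi]$.

The argument principle now bounds the number of zeros of $\psi$ over the interior of $\gamma$. This is a contradiction. ∎

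## 5. Rational points on tame sets

Let $T=T_\nu\to\infty$ and $L=\lceil T^{10}\rceil$. A family $\Sigma=(\Sigma_\nu)$ of finite sets is **large** if $\#\Sigma_\nu\ge T^{1/2+\delta}$ for some fixed $\delta>0$. If we split a large family into $O(T^\varepsilon)$ parts with $\varepsilon$ small enough, one part is large. In particular, a large family in a compact set has a large subfamily shrinking to a point.

A function is **steady** on $\Sigma$ if it has no zero there and the ratio of its largest to its smallest modulus on $\Sigma_\nu$ is bounded.

**Lemma 7.** *Let $Y\subset P'\times P''\subset\mathbb C^m$ be an $e$-dimensional cover, $k:\mathbb C^m\to\mathbb C^{e+1}$ a fixed affine map, and $\varepsilon>0$. There are fixed $d,\kappa$ with the following property. Consider the points $q$ within $L^{-\kappa}$ of $Y\cap(\frac12P'\times P'')$ such that $k(q)\in L^{-1}\mathbb Z^{e+1}$. Their images $k(q)$ lie on $O(L^\varepsilon)$ hypersurfaces of degree at most $d$.*

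*Proof.* For $e=0$ take $\kappa=2$. Now let $e\ge1$, and let $N$ bound the degree of the cover.

Each coordinate of $w''\in P''$ satisfies on $Y$ a monic equation of degree $N$ with bounded holomorphic coefficients on $P'$. There are $M=\binom{d+e+1}{e+1}$ monomials of degree at most $d$ in $k$. On $Y$, each is therefore a combination of the $N'=N^{m-e}$ monomials $w''^\beta$ with all $\beta_j<N$, and the coefficients are bounded holomorphic functions on $P'$.

Cover $\frac12P'$ by $O(L^\varepsilon)$ polydiscs of radius $\varrho=L^{-\varepsilon/2e}$. Take $M$ points of $Y$ over one of them, with centre $w_0'$, and form the determinant of the $M$ monomials at these points. Expand each column in the functions $(w'-w_0')^\gamma w''^\beta$. At most $N'(j+1)^e$ of these have $|\gamma|\le j$, and only terms with distinct pairs $(\gamma,\beta)$ contribute. For large $d$ the determinant is thus $O(\varrho^{cM^{1+1/e}})$, where $c>0$ depends only on $N'$ and $e$.

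Moving the points by $L^{-\kappa}$ changes the determinant by $O(L^{-\kappa})$. At the points $q$ in the statement, the determinant lies in $L^{-dM}\mathbb Z$. Since $M^{1/e}/d\to\infty$, it vanishes for large $\nu$ if $d$ is large and $\kappa=dM+1$. So the points $k(q)$ attached to one small polydisc lie on one hypersurface. ∎

**Proposition 8.** *Let $W\subset\Omega$ be the zero set of finitely many elements of a tame ring $\mathcal A$, and let $k:\Omega\to\mathbb C^M$ be a coordinate projection. Let $\Sigma\subset W$ be a large family in a fixed compact set. Assume that $k(\Sigma)\subset L^{-1}\mathbb Z^M$ and that every point of $\Sigma$ is isolated in its fibre of $k|_W$.*

*(a) A large subfamily lies in an irreducible analytic set $Y\subset W$ such that $k(Y)$ is contained in an irreducible algebraic variety $V$ of bounded degree, and $\dim V=\dim Y$ is the generic rank of $k|_Y$.*

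*(b) Every $c\in\mathcal A$ is zero or steady on some large subfamily.*

*Proof of (a).* Among large subfamilies, choose one whose image under $k$ lies in an irreducible variety $V$ of bounded degree and of least possible dimension $e$. Call it $\Sigma$ again. The fibres of $k|_\Sigma$ are bounded by (T1), so $e\ge1$.

The variety $V$ is cut out by boundedly many polynomials of bounded degree. We may therefore replace $W$ by $W\cap k^{-1}V$. Then $\dim_qW\le e$ for $q\in\Sigma$. We may also assume that $\Sigma$ shrinks to a point $o$. We claim:

$(*)$ *Let $Y'$ be a cover at $o$ of dimension $e'<e$, and let $\Sigma'\subset\Sigma$ be large. For some fixed $\kappa$, a large subfamily of $\Sigma'$ stays at distance greater than $L^{-\kappa}$ from $Y'$.*

To see this, apply Lemma 7, with small $\varepsilon$, to $e'+1$ coordinates of $k$ that are algebraically independent on $V$. If half of $\Sigma'$ were within $L^{-\kappa}$ of $Y'$, a large subfamily would map into a proper subvariety of $V$ of bounded degree. This contradicts the choice of $e$.

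By (T2) and (T3), $(*)$ applies to each $W^{(e')}$ with $e'<e$. So a large subfamily lies in $W^{(e)}$, and then in a single component $Y$. Its points are isolated in their fibres, so $k|_Y$ has generic rank $e$.

*Proof of (b).* Keep $Y$ and $o$. We may assume that $\Sigma\subset Y$ and that $c$ has no zero on $\Sigma$. Take a cover $\pi:Y\cap P\to P'$ at $o$, of fixed degree $N$. Put
$$\Psi(s,\zeta)=\prod_{q\in\pi^{-1}(s)}(\zeta-c(q))=\sum_{i=0}^Na_i(s)\zeta^i,$$
counting multiplicities.

**Claim.** *Let $\eta=\eta_\nu>0$ be any sequence. Along a subsequence there are fixed $j,C$ and an $(e-1)$-dimensional cover $Y'$ at $o$ such that*
$$|a_i(\pi q)|\,\eta^i\le CL^{C\kappa}\,|a_j(\pi q)|\,\eta^j\qquad(0\le i\le N)\tag{6}$$
*whenever $\kappa>0$, $q\in\Sigma$ and $\operatorname{dist}(q,Y')>L^{-\kappa}$.*

Replacing $c$ by $c/\eta$, assume $\eta=1$. The divisor of $\Psi$ is the push-forward of the graph of $c|_{Y\cap P}$. By (T2) for $\mathcal A[v]$, it has bounded volume on compact sets, counting multiplicities. Let $\mathcal G$ be a limit of its support, given by (B).

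Choose $\zeta_0$ with $P'\times\{\zeta_0\}\not\subset\mathcal G$. Then choose linear coordinates $s=(s',s_e)$ and a polydisc $Q'\times Q''\Subset P'$ about $0$, with $Q''\subset\mathbb C$, such that $\mathcal G$ misses $\bar Q'\times\partial Q''\times\{\zeta_0\}$. For $s\in\bar Q'\times\partial Q''$, the roots of $\Psi(s,\cdot)$ stay at least a fixed distance $c_0$ from $\zeta_0$. This has two consequences.

- The quotients $a_i(s)/\Psi(s,\zeta_0)$ are bounded on $\bar Q'\times\partial Q''$.
- The number of zeros of $\Psi(s',\cdot,\zeta)$ in $Q''$ is constant for $s'\in Q'$ and $|\zeta-\zeta_0|<c_0$. By the volume bound, this number is bounded.

Let $\Theta$ be the monic polynomial in $s_e$ with the same divisor as $\Psi(\cdot,\zeta_0)$ on $Q'\times Q''$. It has bounded degree. The functions
$$b_i=\Theta a_i/\Psi(\cdot,\zeta_0)$$
are holomorphic, and they are bounded by the maximum principle in $s_e$. Along a subsequence they converge. Since $\sum b_i\zeta_0^i=\Theta$, some $b_j$ has a nonzero limit. Moreover $|a_i||b_j|=|b_i||a_j|\ll|a_j|$.

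Apply Weierstrass preparation to $b_j$ on a fixed smaller polydisc, adapted to its limit. We get $|b_j|\gg|\Theta_1|$, with $\Theta_1$ monic of bounded degree in one linear coordinate. Put $Z_1=\{\Theta_1=0\}$ and $Y'=\pi^{-1}(Z_1)$. Then $Y'$ is an $(e-1)$-dimensional cover at $o$, and
$$|b_j(s)|\gg\min\{1,\operatorname{dist}(s,Z_1)\}^{O(1)}.$$

It remains to check that $\operatorname{dist}(q,Y')\ll\operatorname{dist}(\pi q,Z_1)^{1/N}$. Given $\tilde s\in Z_1$, choose a linear form $\mu$ of norm one with $|\mu(q-q')|\gg|q-q'|$ for the $N$ points $q'$ over $\tilde s$. The bounded holomorphic function $s\mapsto\prod_{q'\in\pi^{-1}(s)}\mu(q-q')$ vanishes at $\pi q$. So it is $O(|\tilde s-\pi q|)$ at $\tilde s$. This proves the Claim.

Now choose $0<\eta_0\le\dots\le\eta_{N+1}$ such that each interval $[\eta_i,\eta_{i+1}]$ contains $|c(q)|$ for at least $\lfloor\#\Sigma/(N+1)\rfloor$ points $q\in\Sigma$. Apply the Claim to all $N+2$ sequences. Two of them, say $\eta\le\eta'$, give the same index $j$.

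By $(*)$, on a large subfamily we have $\eta\le|c|\le\eta'$, and (6) holds for both $\eta$ and $\eta'$ with a common factor $J=L^{O(1)}\ge1$. Note that $a_j(\pi q)\ne0$, because $a_N=1$.

Suppose $3J\eta\le|c(q)|\le\eta'/(3J)$. Then
$$|a_ic^i|\le3^{-|i-j|}|a_jc^j|\qquad(i\ne j)$$
at $q$, which contradicts $\Psi(\pi q,c(q))=0$. So $|c(q)|$ is within a factor $3J$ of $\eta$ or of $\eta'$. Splitting into $O(\log L)$ dyadic ranges makes $c$ steady. ∎

## 6. Periods on algebraic curves

The exponent $1/2$ comes from the next lemma.

**Lemma 9.** *Let $C\subset\operatorname{Lie}A$ be an irreducible algebraic curve of degree at most $d$. Suppose $C$ is not a translate of the Lie algebra of a one-dimensional algebraic subgroup. Then*
$$\#\{\lambda\in C\cap\Lambda:\ |\lambda|+|p\lambda|^2\le H\}\ll_{A,d,\varepsilon}H^{1/2+\varepsilon}\qquad(H\ge1).$$

*Proof.* Translating by one of the points, assume $0\in C$.

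Suppose first that $p(C)=0$. We are then counting points of $(2\pi i\mathbb Z)^\tau$ on a curve in $\operatorname{Lie}\mathbb T$. If $C$ is a line, the hypothesis leaves only the point $0$. Otherwise use (I).

Now suppose that $C_0=\overline{p(C)}$ is a curve. The fibres of $p|_C$ have at most $d$ points. So it suffices to count the points $p\lambda$. They have size at most $H^{1/2}$ and lie in the period lattice $\Lambda_0$ of $A_0$.

*Case 1: $C_0$ is not a line.* Identify $\Lambda_0\otimes\mathbb C$ with the direct sum of $\operatorname{Lie}A_0$ and its complex conjugate. Our points become integer points on the product of $C_0$ with its conjugate. This is an irreducible surface of degree $(\deg C_0)^2\ge4$ containing no line. If it is defined over $\mathbb Q$, use (I). If not, its rational points lie in its intersection with a distinct $\operatorname{Aut}(\mathbb C)$-conjugate. That intersection has dimension at most one and bounded degree, which gives $O(H^{1/2})$ points.

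*Case 2: $C_0$ is a line and $C\not\subset\Lambda_{\mathbb R}$.* Then $p(C\cap\Lambda_{\mathbb R})$ is semialgebraic, of bounded complexity and of real dimension at most one. It contains $O(H^{1/2})$ of our points.

*Case 3: $C_0$ is a line and $C\subset\Lambda_{\mathbb R}$.* The functions $\operatorname{Re}l_j$ vanish on $C$, hence so do the $l_j$. The map $p$ is injective on their common kernel, so $C$ is a line. If $C\cap\Lambda$ had rank two, $\exp C$ would be a compact complex subgroup, hence algebraic. So the rank is at most one, and there are $O(H^{1/2})$ points. ∎

## 7. Proof of Theorem 5

### 7.1. A minimal counterexample

Suppose the theorem fails. Among quotients of the original group, choose a counterexample with $\dim A$ minimal, and then with $\dim Z$ minimal. We may take $Z$ reduced and irreducible over $K$.

No connected subgroup $B\ne0$ stabilizes $Z$. Otherwise $B\subset G$, and $Z/B\subset X/B$ would be a counterexample in $A/B$. The geometric components of $Z$ are conjugate, so they have the same connected stabilizer. By (U), the union $Z^\flat$ of the positive-dimensional cosets in $Z_{\bar K}$ is a proper closed subset of $Z$. It is Galois invariant, hence defined over $K$.

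Cover $A_0$ by finitely many affine open sets $U_0$ with equivariant trivializations $A|_{U_0}=U_0\times\mathbb T$. Choose a countable differential subfield $K_1\subset K$ such that:

- it contains $z$ and the components of $f$;
- $A$ and the trivializations are defined over its constants;
- $X$, $Z$ and $Z^\flat$ are defined over it.

Its $\mathbb C$-span $K_0$ is a differential ring. Write $K_0$ as an increasing union of finite-dimensional spaces $E_j$.

For some $\delta>0$, the count in Theorem 5 exceeds $T^{1/2+2\delta}$ on a set of $r$ of infinite measure. Choose $r_\nu\to\infty$ in this set so that the following hold at $r_\nu$ with $\varepsilon=1/\nu$:

- estimate (3), and Lemma 4 for $Z$;
- Lemma 2 for $E_1,\dots,E_\nu$;
- Theorem 5 for the first $\nu$ of the countably many proper closed subsets of $Z$ defined over $K_1$.

The last requirement is available by minimality. Put $T=T(r_\nu)$.

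The discs of radius $T^{-4}$ in Lemma 2 contain only $T^{o(1)}$ points of $\mathcal H(Z)$ in total. So some good disc $\Delta=\Delta_\nu$ contains a large family $\Sigma\subset\mathcal H(Z)$. After thinning it by Lemma 4, we have:

**(P1)** The nonzero elements of any fixed $E_j$ are holomorphic on $2\Delta$ and have boundedly many zeros there.

**(P2)** $|f|+|f'|+|pf|^2\le T^{1+o(1)}$ on $2\Delta$.

**(P3)** Distinct points of $\Sigma$ are at least $T^{-4}$ apart.

**(P4)** No large subfamily lies in $\mathcal H(Z_1)$ for a fixed proper closed $Z_1\subset Z$ defined over $K_1$.

Since $K_1$ is a field, each of its nonzero elements has neither zeros nor poles on $2\Delta$ for large $\nu$. So each identity over $K_1$ specializes on all of $2\Delta$ for large $\nu$. Let $t$ be the affine coordinate in which $\Delta$ is the unit disc.

### 7.2. The tame ring

We may assume that $x(\Sigma)$ projects into a fixed compact subset of one $U_0$. Characters $\chi$ of $\mathbb T$ are then functions on $A|_{U_0}$. Those for which $\chi(x)$ is steady on $\Sigma$ form a saturated subgroup. Pass to a large subfamily on which its rank is maximal. Then no further character becomes steady on any large subfamily.

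Choose coordinates $\xi_1,\dots,\xi_\tau$ on $\mathbb T$ such that $\xi_1,\dots,\xi_s$ generate this subgroup. Put
$$\mathbb T'=\{\xi_1=\dots=\xi_s=1\},\qquad\tilde A=A/\mathbb T',\qquad\tilde U=U_0\times\mathbb G_m^s.$$
Write $\tilde x=\exp\tilde f$ for the image of $x$ in $\tilde A$.

There are elements $a=a_\nu$ of the torus of $\tilde A$ such that $\tilde x(\Sigma)-a$ lies in a fixed compact subset of $\tilde U$. We may assume that it shrinks to a point. Choose an affine neighbourhood $U\subset\tilde U$ of this point with étale coordinates $w$. Choose also a small coordinate polydisc $\Omega_1\subset U$ about the point, and a branch $\ell$ of the logarithm of $\tilde A$ on $\Omega_1$.

Let $\mathcal A_0$ be the ring generated by $K_0$ and all sequences of constants. Let $\mathcal A$ be generated by $\mathcal A_0$, $\mathcal O(U)$ and the components of $\ell$.

**Lemma 10.** *The ring $\mathcal A$ is tame on $\{|t|<2\}\times\Omega_1$.*

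*Proof.* The derivatives of $\ell$ lie in $\mathcal O(U)$, so by Lemma 6 we may omit $\ell$.

Consider a square system in the variables $(t,w,v)$, on all of $\{|t|<2\}\times U\times\mathbb C^n$. Its equations and its Jacobian are fixed polynomials over $\mathcal O(U)$ in $v$ and in a finite tuple $b(t)$ from $\mathcal A_0$. Thus the nondegenerate zeros are given by $(b(t),w,v)\in\mathcal V$ for a fixed constructible set $\mathcal V$.

By Chevalley's theorem, their $t$-coordinates form a fixed Boolean combination of zero sets of elements of $\mathcal A_0$. By (P1), each such zero set is the whole disc or has bounded cardinality. The combination is countable, since nondegenerate zeros are isolated. So it has bounded cardinality. For each such $t$, the fibre of $\mathcal V$ is discrete, hence finite of bounded cardinality. ∎

Fix $z_1\in\Sigma$ and put $\alpha=\tilde f(z_1)-\ell(\tilde x(z_1)-a)$, a logarithm of $a$. Let $\Pi:\mathbb C^M\to\operatorname{Lie}\tilde A$ be a linear map taking $\mathbb Z^M$ isomorphically onto the periods of $\tilde A$. Consider the equation
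$$\tilde f(z)-\alpha-\ell(w)=L\,\Pi k,\tag{7}$$
whose components lie in the tame ring $\mathcal A[k]$.

Every $z\in2\Delta$ with $w=\tilde x(z)-a\in\Omega_1$ lifts to a solution $(t,w,k)$ with $k\in L^{-1}\mathbb Z^M$. By (P2), $|k|\le1$. Conversely, every solution with $k\in L^{-1}\mathbb Z^M$ satisfies $a+w=\tilde x(z)$.

Let $\mathcal R$ be the ring of meromorphic functions $c(\tilde x)$ with $c\in\mathcal O(\tilde U)\otimes K_0$. It is closed under differentiation. Translation by $a$ multiplies the $\xi_j$ by constants, so $c(a+w)\in\mathcal A$. Call $z$ a *grid point* if $t\in L^{-1}\mathbb Z[i]$.

**Lemma 11.**

*(a) Let $\Sigma'\subset\frac32\Delta$ be a large family on which $\tilde x-a$ stays in a fixed compact subset of $\Omega_1$. Suppose it consists of zeros of a fixed nonzero $g\in\mathcal R$, or of grid points. Then each $c\in\mathcal R$ is zero or steady on a large subfamily.*

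*(b) Suppose $c_1,\dots,c_4\in\mathcal R$ have no zeros on a large subfamily of $\Sigma$. On a further large subfamily there are a positive function $\delta(z)$ and fixed integers $m_i$ such that each $c_i\delta^{-m_i}$ is steady.*

*Proof.* (a) In the first case, add the equation $g(a+w)=0$ to (7). In the second, add two coordinates $k_1,k_2$ to $k$, together with the equation $t=k_1+ik_2$. In both cases the lifted points are isolated in their fibres. Apply Proposition 8(b).

(b) Let $\zeta=\zeta(z)$ be a point nearest to $z$ among the grid points and the zeros of $c_1c_2c_3c_4$. Put $\delta=|z-\zeta|$. The radius of $\Delta$ is $O(T)$, so $\delta\le T^{-8}$. By (P3), the map $z\mapsto\zeta$ is injective. If $\delta=0$ on a large subfamily, part (a) makes all the $c_i$ steady, and we use the function $1$ in place of $\delta$. So assume $\delta>0$.

By (P2), $\tilde x-a$ stays in a fixed compact subset of $\Omega_1$ on the disc of radius $4\delta$ about $\zeta$. The coordinate $k$ of the lift is constant on this disc. By (T1), each $c_i$ is constant there or takes each value at most $N$ times, with $N$ independent of $z$ and $\nu$.

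By (C), the functions
$$v\longmapsto\frac{c_i(\zeta+(z-\zeta)v)}{\max_{j\le N}|c_i^{(j)}(\zeta)|\,\delta^j},\qquad|v|<4,$$
form a locally bounded family, and $0$ is not a limit function. They have no zeros in $|v-1|<1$. Hurwitz's theorem gives
$$|c_i(z)|\asymp\max_{j\le N}|c_i^{(j)}(\zeta)|\,\delta^j.$$
Pass to a large subfamily on which the maximum is attained at a fixed $j=m_i$, and on which the points $\zeta$ are all of the same kind. Then apply (a) successively to the $c_i^{(m_i)}$ at the points $\zeta$. ∎

### 7.3. All characters are steady

We show that $\mathbb T'$ is trivial. Suppose it is not. Let $\tilde Z\subset\tilde X$ be the closures of the images of $Z\subset X$ in $\tilde A$.

Since $\mathbb T'$ does not stabilize $Z$, the generic fibre of $Z\to\tilde Z$ is a proper subvariety of $\mathbb T'$. So on $Z$ there is a nontrivial relation
$$\sum_\chi c_\chi\,\chi=0.\tag{8}$$
Here the $\chi$ are distinct monomials in $\xi_{s+1},\dots,\xi_\tau$. The $c_\chi$ are regular functions on $\tilde U$ over $K_1$, none identically zero on $\tilde Z$.

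By (P4), we may discard the points where some $c_\chi$ vanishes. At each remaining point the two largest terms of (8) have comparable modulus. So on a large subfamily
$$|\chi_1(x)|\asymp|c_1/c_2|,$$
with fixed $c_1,c_2\in\mathcal R$ and a fixed nontrivial monomial $\chi_1$ in $\xi_{s+1},\dots,\xi_\tau$.

If $\tilde Z\ne\tilde X$, then $\Sigma$ consists of zeros of a nonzero element of $\mathcal R$. Lemma 11(a) makes $\chi_1(x)$ steady on a large subfamily, a contradiction.

If $\tilde Z=\tilde X$, the generic fibre has dimension
$$\dim Z-\dim\tilde X\le\dim X-2-\dim\tilde X\le\dim\mathbb T'-2.$$
So there is a second relation (8) which omits one of the variables occurring in $\chi_1$. It gives $|\chi_2(x)|\asymp|c_3/c_4|$ on a large subfamily, with $\chi_1,\chi_2$ multiplicatively independent.

By Lemma 11(b), both $\chi_i(x)\delta^{-n_i}$ are steady on a large subfamily, for some integers $n_i$. Eliminating $\delta$ makes a nontrivial product of powers of $\chi_1$ and $\chi_2$ steady. This is again a contradiction.

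Hence $\tilde A=A$.

### 7.4. Conclusion

Let $W$ be defined by (7) and the condition $a+w\in Z_z$. Since $Z\ne X$, the lifts of the points of $\Sigma$ are isolated in their fibres over $k$. Take $Y$ and $V$ from Proposition 8(a). Put $u=\alpha+\ell(w)$ and $\lambda=L\Pi k$. On $Y$ we have
$$f(z)=u+\lambda,\qquad\exp u\in Z_z.$$

Let $C$ be the Zariski closure of $L\Pi(V)$. It is irreducible of bounded degree. Since $k:Y\to V$ is generically a local isomorphism, $\dim C$ is the generic rank of $\lambda$ on $Y$.

The fibres of $k$ on the lifted family are bounded by (T1). Together with (P2), this shows:
$$C\text{ contains a large family of periods with }|\lambda|+|p\lambda|^2\le T^{1+o(1)}.\tag{9}$$

Now fix a large $\nu$. For $z_0$ outside a countable set, the following hold for every connected algebraic subgroup $B\ne0$:

**(α)** Every $B$-coset contained in $Z_{z_0}$ lies in $Z^\flat_{z_0}$.

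**(β)** The set $(x(z_0)+B)\cap Z_{z_0}$ is empty or has dimension at most $\dim B-2$.

There are only countably many $B$, so we may treat them one at a time. Statement (α) specializes from $K$. For (β), consider the union of the $B$-cosets meeting $Z$ in dimension at least $\dim B-1$. It is constructible over $K$, of dimension at most $\dim Z+1<\dim X$. So its closure does not contain $x$, and (β) follows by specialization.

The function $z$ is nonconstant on $Y$. By (P4), the condition $\exp u\in Z^\flat_z$ defines a proper analytic subset of $Y$. We can therefore choose a smooth point $q\in Y$ such that:

- $dz\ne0$ at $q$, and $\lambda$ has rank $\dim C$ at $q$;
- $z_0=z(q)$ satisfies (α) and (β);
- $\exp u(q)\notin Z^\flat_{z_0}$.

**Suppose $\dim C\ge2$.** Let $N$ be a small connected neighbourhood of $q$ in $Y\cap\{z=z_0\}$. On $N$ we have $u=f(z_0)-\lambda$, so the generic rank $\varrho$ of $u|_N$ is at least $\dim C-1\ge1$. Let $B\ne0$ be the smallest connected subgroup with a coset containing $\exp u(N)$. By (A),
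$$\dim\overline{u(N)}+\dim\overline{\exp u(N)}\ \ge\ \dim B+\varrho,$$
where the bars denote Zariski closure.

The first term is at most $\dim C\le\varrho+1$. The second is at most $\dim B-1$, by (α) and the choice of $q$. So all these bounds are equalities. In particular $\overline{u(N)}=f(z_0)-C$.

Since $u(N)$ lies in a coset of $\operatorname{Lie}B$, so does $C$. As $C$ contains a period, $\exp C\subset B$. Therefore $(x(z_0)+B)\cap Z_{z_0}$ contains $\overline{\exp u(N)}$, which has dimension $\dim B-1$. This contradicts (β).

**Hence $C$ is a curve**, since (9) excludes a point. By (9) and Lemma 9, $C$ is a translate of $\operatorname{Lie}B$ by a period, for some one-dimensional algebraic subgroup $B$. Then
$$\exp u(q)\in(x(z_0)+B)\cap Z_{z_0},$$
whereas (β) says that this set is empty. This contradiction proves Theorem 5, and with it Theorem 1. ∎
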